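# Injective dual Banach spaces are isomorphic to commutative von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Banach space is isomorphic to a commutative von Neumann algebra if and only if it is injective and isomorphic to a dual space. This settles the isomorphism problem for injective Banach spaces in the class of dual spaces, and gives an isomorphic counterpart of the Dixmier–Grothendieck theorem. In particular, the dual of every $\mathcal L_1$-space, and every space $C(K)$ that is isomorphic to a dual space, is isomorphic to the algebra of continuous functions on a hyperstonean space.

**Contents**

1. Introduction
2. Two selection lemmas
3. Couplings of Cantor groups
4. Channels for an injective dual space
5. Identification of injective dual spaces
6. References

## 1. Introduction

Dixmier [1951] and Grothendieck [1955] showed that $C(K)$ is isometric to a dual Banach space exactly when the compact space $K$ is hyperstonean. After Sakai [1956], the existence of a predual became a definition of von Neumann algebras. Pavlov [2022] starts from this definition and identifies the opposite category of commutative von Neumann algebras with the categories of hyperstonean spaces, measurable locales, and compact strictly localizable enhanced measurable spaces.

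These algebras can also be recognized without their multiplication. A Banach space is *injective* if it is complemented in every Banach space containing it, and *1-injective* if the projections can be chosen of norm one. By Goodner [1950.a], Nachbin [1950.b], Kelley [1952.a], and Hasumi [1958], the 1-injective spaces are the spaces $C(K)$ with $K$ Stonean. Hence the 1-injective dual spaces are exactly the commutative von Neumann algebras.

All of this depends on the exact norm. For example, if $K$ is the Stone space of the regular open algebra of $[0,1]$, then $C(K)$ is isomorphic to $\ell^\infty$ but is not a von Neumann algebra. The central isomorphic question, which dates from the 1950s, asks whether every injective space is isomorphic to a 1-injective one; see Zippin [2003] and Avilés et al. [2016.a].

The closest earlier results are the following. Lindenstrauss [1967] proved that infinite-dimensional injective subspaces of $\ell^\infty$ are isomorphic to $\ell^\infty$, which covers duals of separable spaces. Rosenthal [1970.a] studied injective dual spaces in general and classified the spaces $L^\infty(\mu)$ for finite $\mu$. Haydon [1978.a] proved that every injective *bidual* space is isomorphic to some $\ell^\infty(\kappa)$. To our knowledge, the case of dual spaces has remained open, even for spaces $C(K)$; see Dales–Dashiell–Lau–Strauss [2016.b] for the latter. We settle it in ZFC.

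For cardinals $\mathfrak n$ and $\kappa$, let $U(\mathfrak n,\kappa)$ be the $\ell^\infty$-sum of $\mathfrak n$ copies of $L^\infty(\{\pm1\}^\kappa)$. In particular, $U(\mathfrak n,0)=\ell^\infty(\mathfrak n)$.

**Theorem 1.1.** For an infinite-dimensional real or complex Banach space $X$, the following conditions are equivalent.

1. $X$ is injective and is isomorphic to a dual space.
2. $X$ is isomorphic both to a dual space and to a complemented subspace of some $C(K)$.
3. $X$ is isomorphic to the dual of an $\mathcal L_1$-space.
4. $X$ is isomorphic to a commutative von Neumann algebra, that is, to $C(K)$ with $K$ hyperstonean.
5. $X$ is isomorphic to a finite direct sum of spaces $U(\mathfrak n,\kappa)$ with $\mathfrak n$ infinite.

*Proof.* Clearly (5) implies (4), and (4) implies (2) and (3). Duals of $\mathcal L_1$-spaces are injective (Lindenstrauss–Rosenthal [1969]), so (3) implies (1). Under (2), the space $X$ is complemented in $X^{**}$, which is isomorphic to a complemented subspace of the injective space $C(K)^{**}$. Thus (2) implies (1). The implication from (1) to (5) is Theorem 5.2. ∎

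**Corollary 1.2.** Each of the following is isomorphic, as a Banach space, to a commutative von Neumann algebra:

- a commutative C\*-algebra that is isomorphic to a dual space;
- a weak\* closed complemented subspace of a commutative von Neumann algebra;
- the dual of a complemented subspace of an $L^1$-space.

Moreover, every infinite-dimensional injective dual space $X$ is isomorphic to $X\oplus X$ and to $\ell^\infty(X)$.

*Proof.* The listed spaces are finite-dimensional or satisfy (2). The last claim follows from (5). ∎

Duality cannot be omitted from (1), since Rosenthal [1970.a] found a 1-injective space that is not isomorphic to a dual space.

The main task is to construct copies of $L^\infty(\{\pm1\}^\kappa)$ in $X$ for uncountable $\kappa$, with uniform constants. A copy of $\ell^\infty(\kappa)$ would contain one, but $X$ need not contain even $\ell^\infty(\aleph_1)$. Injectivity supplies an operator on an $L^1$-space that fixes the predual of $X$. We regard its kernel as a noisy channel. If the range of the operator is large, then many input bits are correlated with output bits, although possibly very weakly. Repetition and majority voting amplify these correlations. We can then prescribe finitely many decoded bits while the others remain uniformly distributed, and this detects the essential supremum of an arbitrary measurable function.

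### 1.3. Structure of the paper

Section 2 contains two combinatorial tools. Section 3 proves the decoding statement, Proposition 3.7. Section 4 uses it to embed spaces $U(\mathfrak n,\kappa)$ in $X$. Section 5 shows that $X$ embeds in a finite sum of these spaces and concludes by the decomposition method of Pełczyński [1960].

Several ingredients adapt known techniques. Lemma 2.3 is a variant of Rosenthal's disjointification lemma [1970.b], proved by Kupka's method [1974]. The representation of operators on $L^1$ by measures is classical; compare Kalton [1978.b]. Selection arguments for uncountable families of measurable functions appear in Enflo–Rosenthal [1973] and Haydon [1978.a].

### 1.4. Prerequisites

Besides Fodor's pressing-down lemma and elementary Banach lattice theory, we use the following facts, valid for both scalar fields.

- Commutative von Neumann algebras, including the spaces $C(K)^{**}$ and $U(\mathfrak n,\kappa)$, are injective.
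- The dual of $C(K)$ is isometric to an $\ell^1$-sum of spaces $L^1(\{\pm1\}^\Gamma)$, where $\Gamma$ may be empty (Kakutani [1941], Maharam [1942]).
- Every infinite-dimensional injective space contains a copy of $\ell^\infty$ (Rosenthal [1970.b]).

### 1.5. Conventions

Operators are bounded and linear, and embeddings are isomorphic embeddings. The symbol $\bigoplus$ denotes an $\ell^\infty$-sum. The *density* of a normed space is the least cardinality of a dense subset.

The group $D_\Gamma=\{\pm1\}^\Gamma$ carries its Baire σ-algebra and its Haar probability $\mu$. Every measurable function on it depends on countably many coordinates. For finite $F\subset\Gamma$, the Walsh function $w_F$ is the product of the coordinates in $F$.

For $f\in L^\infty(D_\Gamma)$, a finite set $H\subset\Gamma$, and $s\in\{\pm1\}^H$, let $f_{H,s}$ be the average of $f$ over the cylinder determined by $s$. Martingale convergence gives
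$$\|f\|_\infty=\sup_{H,s}|f_{H,s}|.$$

## 2. Two selection lemmas

**Lemma 2.1.** Let $\kappa$ be a regular uncountable cardinal and $(u_\xi)_{\xi<\kappa}$ a bounded family in a real Hilbert space. There is a vector $v$ with the following property. If $Q$ is the orthogonal projection onto a subspace of density less than $\kappa$ and $\varepsilon>0$, then $\|Q(u_\xi-v)\|<\varepsilon$ for $\kappa$ many $\xi$.

*Proof.* For $\xi\le\kappa$, let $Q_\xi$ be the projection onto the closed span $H_\xi$ of $\{u_\beta:\beta<\xi\}$. For limit $\xi<\kappa$, the vector $Q_\xi u_\xi$ lies within $2^{-n}$ of a finite rational combination of vectors $u_\beta$ with $\beta<\xi$.

Apply Fodor's lemma and the $\kappa$-completeness of the nonstationary ideal successively for each $n$. We obtain stationary sets $\Sigma_1\supset\Sigma_2\supset\cdots$ and vectors $v_n\in H_\kappa$ such that $\|Q_\xi u_\xi-v_n\|<2^{-n}$ for $\xi\in\Sigma_n$. Since $\|v_n-v_l\|<2^{-n}+2^{-l}$, the vectors $v_n$ converge to some $v\in H_\kappa$, and
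$$\|Q_\xi u_\xi-v\|\le 2^{1-n}\qquad(\xi\in\Sigma_n).$$

By regularity, the range of $Q_\kappa Q$ lies in $H_\xi$ for all sufficiently large $\xi<\kappa$. For such $\xi\in\Sigma_n$ and any unit vector $h$ in the range of $Q$,
$$|\langle u_\xi-v,h\rangle|=|\langle u_\xi-v,Q_\kappa h\rangle|=|\langle Q_\xi u_\xi-v,Q_\kappa h\rangle|\le2^{1-n}.\qquad∎$$

**Definition 2.2.** Let $\mathfrak n$ be an infinite cardinal and $C$ a nonempty set of cardinals with $|C|\le\mathfrak n$. The *type* of $(t,\kappa)\in\mathfrak n\times C$ is $\kappa$. A subset of $\mathfrak n\times C$ is *full* if, for every $\kappa\in C$, it has $\mathfrak n$ elements of type at least $\kappa$.

If $K$ is full, a recursion of length $\mathfrak n$ gives an injection $\mathfrak n\times C\to K$ that does not decrease types. Since $\mathfrak n\cdot\mathfrak n=\mathfrak n$, every full set contains $\mathfrak n$ disjoint full sets.

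**Lemma 2.3.** For $k\in\mathfrak n\times C$, let $m_k$ be positive finitely additive measures on the power set of $\mathfrak n\times C$, with uniformly bounded masses. For every $\varepsilon>0$ there is a full set $K$ such that $m_k(K\setminus\{k\})\le\varepsilon$ for all $k\in K$.

*Proof.* Suppose not. The elements of type at least $\kappa$ in a full set again form a full set. Hence every full set $K$ contains, for each $\kappa\in C$, an element $k$ of type at least $\kappa$ with $m_k(K\setminus\{k\})>\varepsilon$.

Given a full set $K_0$, choose disjoint full subsets indexed by $(t,\kappa)\in\mathfrak n\times C$. From the subset indexed by $(t,\kappa)$, select such an element of type at least $\kappa$. The selected elements form a full set $K_1\subset K_0$, and
$$m_k(K_1\setminus\{k\})\le m_k(K_0\setminus\{k\})-\varepsilon\qquad(k\in K_1).$$
Finitely many repetitions produce a negative mass, a contradiction. ∎

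## 3. Couplings of Cantor groups

Fix $G=D_\Gamma$ and a finite set $\Lambda$. Points of $G\times\Lambda\times G$ are written $(x,j,z)$. We call $x$ the *input* and $(j,z)$ the *output*.

**Definition 3.1.** A *coupling* is a finite positive measure $\rho$ on $G\times\Lambda\times G$ whose $x$-marginal and $z$-marginal are absolutely continuous with respect to $\mu$.

The *rank* of a finite scalar measure on this space is the number of $\gamma\in\Gamma$ for which it is not invariant under changing the sign of $z_\gamma$.

A measurable set $Z$ is *$\kappa$-large* for $\rho$ if $1_N\rho$ has rank at least $\kappa$ for every nonnull measurable $N\subset Z$.

For the rest of the section, $\rho$ is a coupling. For $S\subset\Gamma$, let $\mathcal B_S$ be the σ-algebra generated by $j$, $x|_S$, and $z|_S$. Let $\mathbb E_S$ be the conditional expectation onto $\mathcal B_S$ with respect to $\rho$.

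**Lemma 3.2.** Multiplying a measure by a bounded measurable function increases its rank by at most $\aleph_0$. If $\operatorname{cf}\kappa>\aleph_0$, there is a $\kappa$-large set $Z$ such that $1_{Z^c}\rho$ has rank less than $\kappa$.

*Proof.* The first claim holds because the function depends on countably many coordinates. It follows that the sets $N$ for which $1_N\rho$ has rank less than $\kappa$ form a σ-ideal. Take $Z^c$ to be a member of maximal measure. ∎

**Lemma 3.3.** Every $S\subset\Gamma$ is contained in a set $\bar S$ with $|\bar S|\le|S|+\aleph_0$ such that, for every finite $F\not\subset\bar S$,
$$\mathbb E_{\bar S}\,w_F(x)=\mathbb E_{\bar S}\,w_F(z)=0.$$

*Proof.* For finite $A,A'\subset\Gamma$, consider the measures $1_{\{j=j_0\}}w_A(x)w_{A'}(z)\rho$ with $j_0\in\Lambda$. Their $x$-marginals and $z$-marginals have Radon–Nikodym derivatives depending on a countable set $c(A,A')$ of coordinates.

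Let $\bar S$ be the least superset of $S$ that contains $c(A,A')$ whenever it contains $A\cup A'$. If $F\not\subset\bar S$, then $w_F(x)$ and $w_F(z)$ are orthogonal to every function $1_{\{j=j_0\}}w_A(x)w_{A'}(z)$ with $A,A'\subset\bar S$. These functions span a dense subspace of $L^2(\mathcal B_{\bar S},\rho)$. ∎

**Definition 3.4.** Let $\kappa$ be regular and uncountable. A real function $v\in L^1(\rho)$ is a *$\kappa$-correlation* if, for every $S\subset\Gamma$ with $|S|<\kappa$ and every $\varepsilon>0$, there are finite sets $F\not\subset S$ and $F'\not\subset S$ such that
$$\|\mathbb E_S(w_F(x)w_{F'}(z)-v)\|_1<\varepsilon.$$

**Lemma 3.5.** If $v$ is a $\kappa$-correlation, then $|v|\le1$ and $v^2$ is a $\kappa$-correlation. If $N$ is a nonnull subset of a $\kappa$-large set, then some $\kappa$-correlation is not almost everywhere zero on $N$.

*Proof.* In Definition 3.4 we may enlarge $S$, so assume that $v$ is $\mathcal B_S$-measurable. Then $v$ is an $L^1$-limit of functions bounded by one.

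Choose $u_1=w_{F_1}(x)w_{F_1'}(z)$ as in the definition for $S$. Then choose $u_2=w_{F_2}(x)w_{F_2'}(z)$ for $S'=S\cup F_1\cup F_1'$. Neither $F_1\triangle F_2$ nor $F_1'\triangle F_2'$ is contained in $S$, and
$$\mathbb E_S(u_1u_2-v^2)=\mathbb E_S\bigl(u_1\mathbb E_{S'}(u_2-v)\bigr)+v\,\mathbb E_S(u_1-v)$$
has norm less than $2\varepsilon$. This proves the first assertion.

For the second, we choose $j_\xi,F_\xi,F_\xi'$ recursively for $\xi<\kappa$. At step $\xi$, let $S$ consist of the coordinates already used and a countable set of coordinates determining $N$. Since $|\bar S|<\kappa$, the measure $1_N\rho$ is not invariant under changing the sign of $z_\gamma$ for some $\gamma\notin\bar S$. Hence there are $j_\xi$, $F_\xi$, and $F_\xi'\ni\gamma$ such that
$$\int_{N\cap\{j=j_\xi\}}u_\xi\,d\rho\ne0,\qquad\text{where }u_\xi=w_{F_\xi}(x)w_{F_\xi'}(z).$$
Lemma 3.3 forces $F_\xi\not\subset\bar S$ as well.

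Thus the sets $F_\xi$ are pairwise distinct, and so are the sets $F'_\xi$. Passing to a subfamily of size $\kappa$, assume that $j_\xi=j_0$ is constant and that the absolute values of the integrals are bounded away from zero.

Apply Lemma 2.1 in $L^2(\rho)$ to obtain $v$. If $|S|<\kappa$, then $L^2(\mathcal B_S,\rho)$ has density less than $\kappa$, and $S$ contains fewer than $\kappa$ of the sets $F_\xi,F_\xi'$. So $v$ is a $\kappa$-correlation. Projecting onto the span of $1_{N\cap\{j=j_0\}}$ shows that the integral of $v$ over this set is nonzero. ∎

A function on $\{\pm1\}^n$ has a unique extension to $[-1,1]^n$ that is affine in each variable. The value of the extension at $t$ is the expectation of the function on independent signs with means $t_1,\dots,t_n$. For odd $n$, let $M_n$ be this extension of the majority function $\operatorname{sign}(t_1+\dots+t_n)$.

**Lemma 3.6.** Suppose $\kappa$ is regular and uncountable, $Z$ is $\kappa$-large, and $\delta>0$. There are an odd $n$ and $\kappa$-correlations $v_1,\dots,v_n$ such that
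$$\int_Z\bigl(1-M_n(v_1,\dots,v_n)\bigr)\,d\rho<\delta.$$

*Proof.* By Lemma 3.5 and exhaustion, the supports of countably many nonnegative $\kappa$-correlations cover $Z$ up to a null set. Choose a finite list of them, of odd length, whose sum is positive on $Z$ outside a set of measure less than $\delta/4$. Repeat this list $r$ times, with $r$ odd. By the weak law of large numbers, the corresponding values of $M_n$ tend to $1$ as $r\to\infty$ wherever the sum is positive. Since $0\le1-M_n\le2$, dominated convergence completes the proof. ∎

In the next proposition, weighting the input by $p_{H,s}$ makes the decoded output $b(z)$ nearly uniform on the cylinder determined by $s$.

**Proposition 3.7.** Suppose $\operatorname{cf}\kappa>\aleph_0$, the set $S\subset\Gamma$ is countable, and $Z\in\mathcal B_S$ is $\kappa$-large. Let $m\ge1$ and $\delta>0$. There is a measure-preserving map $b:G\to D_\kappa$ with the following property.

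For every $H\subset\kappa$ with $|H|\le m$ and every $s\in\{\pm1\}^H$, there is a bounded function $p=p_{H,s}\ge0$ on $G$, of $\mu$-integral one and $\mu$-independent of the coordinates in $S$, such that
$$\int\psi\,p(x)\,d\rho=\int\psi\,d\rho,\tag{a}$$
$$\left|\int_Z\psi\,p(x)f(b(z))\,d\rho-f_{H,s}\int_Z\psi\,d\rho\right|\le\delta\tag{b}$$
for every $\mathcal B_S$-measurable $\psi$ with $|\psi|\le1$ and every $f\in L^\infty(D_\kappa)$ with $\|f\|\le1$.

The conclusion also holds for $\kappa=0$ and arbitrary $Z$, with $p=1$.

*Proof.* The case $\kappa=0$ is trivial, so assume $\operatorname{cf}\kappa>\aleph_0$.

*Choice of correlations.* If $\kappa$ is regular, put $\mathcal K=\{\kappa\}$. Otherwise, let $\mathcal K$ be a cofinal set of $\operatorname{cf}\kappa$ regular cardinals in the interval $(\operatorname{cf}\kappa,\kappa)$.

For each $\kappa'\in\mathcal K$, choose a list of $\kappa'$-correlations by Lemma 3.6, with error $\delta/(2m)$. Since $\operatorname{cf}\kappa>\aleph_0$, we may pass to a cofinal subset of $\mathcal K$ on which all lists have the same length $n$.

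Choose an infinite set $S_0\supset S$ such that all the chosen correlations are $\mathcal B_{S_0}$-measurable. We can take $S_0$ countable in the regular case and of size at most $\operatorname{cf}\kappa$ in the singular case.

For each $\alpha<\kappa$, choose $\kappa'\in\mathcal K$ greater than $|\alpha|+|S_0|$, and write its list as $v_{\alpha,1},\dots,v_{\alpha,n}$. Finally, choose $\varepsilon>0$ with $mn2^{mn}\varepsilon\le\delta/2$.

*Construction of $b$ and $p$.* Order the pairs $\iota=(\alpha,k)\in\kappa\times\{1,\dots,n\}$ lexicographically. We choose finite sets $F_\iota,F_\iota'$ recursively.

At step $\iota$, apply Lemma 3.3 to the union of $S_0$ and all previously chosen finite sets, and call the result $S_\iota$. Its size is at most $|\alpha|+|S_0|$. Definition 3.4 supplies $F_\iota,F'_\iota\not\subset S_\iota$ such that $g_\iota=w_{F_\iota}(x)$ and $g'_\iota=w_{F'_\iota}(z)$ satisfy
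$$\mathbb E_{S_\iota}g_\iota=\mathbb E_{S_\iota}g'_\iota=0,\qquad\|\mathbb E_{S_\iota}(g_\iota g'_\iota)-v_\iota\|_1<\varepsilon.\tag{1}$$

Each chosen finite set contains a coordinate outside $S_0$ and outside all sets chosen at earlier steps. Therefore, under $\mu$, the $g_\iota$ are independent uniform signs, jointly independent of the coordinates in $S_0$. The same is true of the $g'_\iota$. Put
$$b_\alpha=M_n(g'_{\alpha,1},\dots,g'_{\alpha,n}),\qquad p=\prod_{\alpha\in H}\prod_{k=1}^n(1+s_\alpha g_{\alpha,k}).$$
Then $b=(b_\alpha)_{\alpha<\kappa}$ is measure preserving, and $p$ has the required properties under $\mu$. Removing the factors of $p$ in decreasing order by (1) proves (a).

*Comparison with independent signs.* Let $\Phi$ be a function of a point of $G\times\Lambda\times G$ and finitely many signs $t_\iota$. Assume that it is $\mathcal B_{S_0}$-measurable in the first argument and that $|\Phi|\le1$. Extend it affinely in each $t_\iota$. Put $t^*_{\alpha,k}=s_\alpha v_{\alpha,k}$ for $\alpha\in H$, and $t^*_{\alpha,k}=0$ otherwise. We claim that
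$$\left|\int p\,\Phi(\cdot,g')\,d\rho-\int\Phi(\cdot,t^*)\,d\rho\right|\le mn2^{mn}\varepsilon.\tag{2}$$

Let $\iota=(\alpha,k)$ be the largest index occurring in $p$ or $\Phi$. Write $\Phi=\Phi_0+t_\iota\Phi_1$, so that $|\Phi_1|\le1$. The factors of $p$ with smaller indices are $\mathcal B_{S_\iota}$-measurable, and so are $\Phi_0$ and $\Phi_1$ evaluated at $g'$.

If $\alpha\notin H$, then (1) shows that substituting $0$ for $g'_\iota$ leaves the integral unchanged. If $\alpha\in H$, then
$$\mathbb E_{S_\iota}\bigl((1+s_\alpha g_\iota)(\Phi_0+g'_\iota\Phi_1)\bigr)=\Phi_0+s_\alpha\Phi_1\,\mathbb E_{S_\iota}(g_\iota g'_\iota).$$
So deleting the factor $1+s_\alpha g_\iota$ and substituting $s_\alpha v_\iota$ for $g'_\iota$ changes the integral by at most $2^{mn}\varepsilon$.

In both cases the resulting function again satisfies the assumptions on $\Phi$, so we can continue. The second case occurs at most $mn$ times, which proves (2).

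*Proof of (b).* Suppose first that $f$ depends on finitely many coordinates. Apply (2) to
$$\Phi=1_Z\,\psi\,f\bigl((M_n(t_{\alpha,1},\dots,t_{\alpha,n}))_\alpha\bigr).$$
For independent signs with means $t^*$, the majorities are independent. Those with $\alpha\notin H$ are uniform. For $\alpha\in H$, the majority differs from $s_\alpha$ with probability $\frac12(1-M_n(v_{\alpha,1},\dots,v_{\alpha,n}))$. Consequently,
$$|\Phi(\cdot,t^*)-1_Z\psi f_{H,s}|\le1_Z\sum_{\alpha\in H}\bigl(1-M_n(v_{\alpha,1},\dots,v_{\alpha,n})\bigr).$$
The right side has integral at most $\delta/2$, so (2) gives (b).

A general $f$ is a limit in measure of functions bounded by one that depend on finitely many coordinates. Since $b$ preserves measure and the $z$-marginal of $\rho$ is absolutely continuous, (b) passes to the limit. ∎

## 4. Channels for an injective dual space

From now on, $X$ is an infinite-dimensional injective space isomorphic to a dual space. We first represent it using an operator on an $L^1$-space, and then apply Section 3 to the kernel of this operator.

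### 4.1. The associated kernel

For sets $I$ and $\Gamma$, put $G=D_\Gamma$ and $\Omega=I\times G$. We also write $\mu$ for the product of counting measure and Haar measure on $\Omega$. Let $L=L^1(\Omega)$, so that $L^*=L^\infty(\Omega)=\bigoplus_{i\in I}L^\infty(G)$.

**Proposition 4.2.** Up to isomorphism, $X=Y^*$ for a closed subspace $Y$ of such a space $L$, with the following properties.

- For each $i\in I$, the space $Y_i$ of restrictions of elements of $Y$ to $\{i\}\times G$ is nonzero. If $d_i\ge\aleph_0$ is its density, its elements depend on a set $\Gamma_i$ of $d_i$ coordinates.
- The restriction map $R:L^\infty(\Omega)\to X$ has a bounded linear right inverse $E$ with values in $\bigoplus_iL^\infty(D_{\Gamma_i})$.

*Proof.* Write $X=Y^*$, embed $X$ in some $C(K)$, and choose a projection $\Pi:C(K)\to X$. The restriction of $\Pi^*$ to $Y\subset X^*$ embeds $Y$ in $C(K)^*$. Evaluation at $a\in X\subset C(K)$ extends the functional $a$ from this copy of $Y$ to $C(K)^*$. The extension is linear and bounded in $a$.

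By §1.4, $C(K)^*$ is a complemented subspace of some $L$ with $\Gamma$ infinite. Composing with the projection extends the functionals to $L$. Discard the indices with $Y_i=0$.

Choose $\Gamma_i$ of size $d_i$ containing the coordinates on which a dense subset of $Y_i$ depends. Conditional expectation onto $\Gamma_i$ in each summand fixes $Y$. Composing the extensions with it gives $E$. ∎

We fix these data and put
$$\tau=|I|+\aleph_0,\qquad P=ER.$$
Every operator on $L^\infty(\Omega)$ is order bounded, and this lattice is Dedekind complete. Hence there is a positive operator $W$ on it such that $|Ph|\le W|h|$ for all $h$.

The space $L$ is a projection band in $L^{**}$. We call the two components of a functional its *normal* and *singular* parts. For $f\in L$, let $Tf\in L$ be the normal part of $P^*f$. For $y\in Y$ we have $\langle y,Ph\rangle=\langle y,h\rangle$, so
$$Ty=y.$$

For $q\in L$ with $q\ge0$, let $m_q$ be the positive functional $h\mapsto\langle q,Wh\rangle$.

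**Lemma 4.3.** Let $q\in L$ be nonnegative, $\Lambda\subset I$ finite, and $\eta>0$. The singular part of $m_q$ vanishes on $(\Lambda\times G)\setminus B$ for some set $B$ with $\mu(B)<\eta$.

If this singular part vanishes on a set $A$, then $\langle f,Ph\rangle=\langle Tf,h\rangle$ whenever $h$ is supported in $A$ and $|f|$ is bounded by a multiple of $q$.

*Proof.* The first claim is due to Yosida–Hewitt [1952.b]. The singular part $\varphi$ is lattice-disjoint from $\mu|_{\Lambda\times G}$. So for $k\ge1$ there are sets $B_k\subset\Lambda\times G$ with
$$\mu(B_k)+\varphi((\Lambda\times G)\setminus B_k)<\eta2^{-k}.$$
Take $B=\bigcup_kB_k$.

If $|f|\le cq$, then $|P^*f|\le cm_q$. The same inequality holds for the singular parts, which proves the second claim. ∎

**Lemma 4.4.** There are finite scalar measures $\pi_{ij}$ on $G\times G$, for $i,j\in I$, such that
$$\langle Tf,h\rangle=\sum_{i,j}\int f(i,x)h(j,z)\,d\pi_{ij}(x,z).$$
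Their variations $\rho_{ij}$ are couplings, and the $x$-marginal of $\sum_j\rho_{ij}$ is at most $\|T\|\mu$. The rank of $\pi_{ij}$ is at most $\min(d_i,d_j)$.

*Proof.* For clopen $A,B\subset G$, put $\pi_{ij}(A\times B)=\langle T1_{\{i\}\times A},1_{\{j\}\times B}\rangle$. For a finite clopen partition $(A_k)$ of $A$,
$$\sum_k\|T1_{\{i\}\times A_k}\|\le\|T\|\mu(A).$$
Thus $\pi_{ij}$ has bounded variation and extends to a measure by compactness. The same inequality gives the bound on the $x$-marginal.

As $(A_k)$ runs over the finite clopen partitions of $G$, the functions $\sum_k|T1_{\{i\}\times A_k}|$ form a norm-bounded increasing net in $L$. This net converges in norm. The $j$th component of its limit is the Radon–Nikodym derivative of the $z$-marginal of $\rho_{ij}$. The integral formula now follows by approximation.

For $\gamma\notin\Gamma_j$, changing the sign of coordinate $\gamma$ in $\{j\}\times G$ fixes $Y$ pointwise. It therefore fixes $P^*f$, and hence its normal part $Tf$. So the rank of $\pi_{ij}$ is at most $d_j$.

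By the condition on the range of $E$, the restriction of $T$ to the $i$th summand factors through conditional expectation onto $\Gamma_i$. Its range therefore has density at most $d_i$ and depends on at most $d_i$ coordinates. So the rank is at most $d_i$. ∎

Write $\pi_{ij}=\theta\rho_{ij}$ with $|\theta|=1$. For finite $\Lambda\subset I$, the measures $\rho_{ij}$ with $j\in\Lambda$ form a coupling $\rho_{i\Lambda}$ on $G\times\Lambda\times G$.

### 4.5. Existence of channels

**Definition 4.6.** The cardinal $0$ is *admissible*. A cardinal $\kappa>\tau$ is *admissible* if $\kappa\le d_i$ for some $i$ and there is a cardinal $\kappa_0$ such that
$$\tau\le\kappa_0<\kappa,\qquad\aleph_0+|\{i:d_i>\kappa_0\}|<\operatorname{cf}\kappa.$$

In particular, every regular $\kappa$ with $\tau<\kappa\le d_i$ for some $i$ is admissible.

For admissible $\kappa\ne0$, let $Z_{ij}^\kappa$ be the set supplied by Lemma 3.2 for $\rho_{ij}$. Put $Z^0_{ij}=G\times G$. When $i$, $\Lambda$, and $\kappa$ are understood, we write $\rho=\rho_{i\Lambda}$ and denote by $Z$ the set with slices $Z^\kappa_{ij}$. It is $\kappa$-large for $\rho$.

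**Definition 4.7.** A *channel* of admissible type $\kappa$ consists of

- an index $i\in I$ and a finite set $\Lambda\subset I$;
- a bounded function $q\ge0$ of integral one, supported in $\{i\}\times G$;
- a measurable function $\sigma$ with $|\sigma|\le1$, supported in $\Lambda\times G$.

We require the singular part of $m_q$ to vanish on the *support* $\{\sigma\ne0\}$ of the channel. The *gain* of the channel is
$$\operatorname{Re}\int_Zq\sigma\theta\,d\rho-\int_{Z^c}q|\sigma|\,d\rho,$$
where $q$ is evaluated at the input and $\sigma$ at the output.

**Remark 4.8.** Let $\nu$ be the output marginal of $q\rho$. It is a finite measure on $\Omega$, absolutely continuous with respect to $\mu$. Setting $\sigma$ equal to zero on a set $B$ produces a channel whose gain differs by at most $\nu(B)$.

Call $I_0\subset I$ *invariant* if $\pi_{ij}=0$ whenever $i\in I_0$ and $j\notin I_0$. For each $i$, only countably many $\pi_{ij}$ are nonzero. Thus every $J\subset I$ lies in an invariant set of size at most $|J|+\aleph_0$.

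**Proposition 4.9.** Suppose $\kappa$ is admissible, $I_0$ is invariant, and $d_i\ge\kappa$ for some $i\notin I_0$. There is a channel of type $\kappa$ with $\Lambda\cap I_0=\emptyset$ and gain greater than $5/8$.

*Proof.* Let $\chi$ be multiplication by the indicator of $(I\setminus I_0)\times G$. Invariance gives $\chi T=\chi T\chi$, so $\chi T$ is the identity on $\chi Y$.

Write $\chi T=T'+T''$, where $T'$ and $T''$ are obtained by restricting each $\pi_{ij}$, $j\notin I_0$, to $Z^\kappa_{ij}$ and to its complement respectively. By Lemma 4.4, both are operators on $L$.

We claim that $\|T'\|\ge1$. If $\kappa=0$, this follows from $T''=0$ and $\chi Y\ne0$.

Otherwise, take $\kappa_0$ from Definition 4.6. Every measure in the kernel of $T''$ has rank less than $\kappa$. By Lemmas 3.2 and 4.4, its rank is at most $\kappa_0$ unless both $d_i$ and $d_j$ exceed $\kappa_0$. There are fewer than $\operatorname{cf}\kappa$ such exceptional pairs, and at most $\tau$ pairs altogether. Hence the range of $T''$ depends on fewer than $\kappa$ coordinates, and so has density less than $\kappa$.

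If $\|T'\|<1$, then
$$\chi Y\subset(1-T')^{-1}T''L.$$
This is impossible, since $\chi Y$ has density at least $\kappa$. The claim follows.

The norm of $T'$ is at most the supremum over $i$ of the $L^\infty$-norms of the Radon–Nikodym derivatives of the $x$-marginals of $\sum_{j\notin I_0}1_{Z^\kappa_{ij}}\rho_{ij}$. By monotone convergence, there are $i\in I$, a finite set $\Lambda\subset I\setminus I_0$, and a nonnull set $A\subset G$ such that
$$\rho(Z\cap\{x\in A'\})\ge\tfrac34\mu(A')\qquad\text{for every measurable }A'\subset A.$$

Approximate $1_Z\bar\theta$ in $L^1(\rho)$, with error less than $\mu(A)/16$, by a function of modulus at most one depending on finitely many coordinates. Write this function as $\sum_k1_{A_k}(x)\sigma_k(j,z)$ for a finite partition $(A_k)$ of $G$. For some $k$, the set $A'=A\cap A_k$ is nonnull and the error over $\{x\in A'\}$ is less than $\mu(A')/16$.

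Put $q=1_{A'}/\mu(A')$ and $\sigma=\sigma_k$. The expression defining the gain is at least
$$\int_Zq\,d\rho-\int q\,|\sigma-1_Z\bar\theta|\,d\rho>\tfrac{11}{16}.$$
Finally, set $\sigma$ equal to zero on a set $B$ supplied by Lemma 4.3. If $\mu(B)$ is small enough, the estimate of Remark 4.8 shows that the resulting channel has gain greater than $5/8$. ∎

**Lemma 4.10.** For every admissible $\kappa\ne0$ and every $\eta>0$, there is a channel of type $\kappa$ with gain greater than $5/8$ and support of measure less than $\eta$.

*Proof.* Take a channel from Proposition 4.9 with $I_0=\emptyset$. Choose a nonempty finite set $H\subset\kappa$ with $|\Lambda|2^{-|H|}<\eta$, and let $f$ be the indicator of the cylinder determined by some $s\in\{\pm1\}^H$.

Apply Proposition 3.7 with $m=|H|$ and with $q,\sigma,\theta,Z$ measurable for $\mathcal B_S$. Replace $q$ by $qp_{H,s}$ and $\sigma$ by $\sigma\cdot(f\circ b)$. Since $p_{H,s}$ is bounded, this is again a channel. Its support has measure less than $\eta$.

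By (a), the integral over $Z^c$ in the gain does not increase. By (b), the integral over $Z$ changes by at most $\delta\|q\|_\infty$. Take $\delta$ small enough. ∎

### 4.11. Sums of channels

**Proposition 4.12.** Let $\mathfrak n$ be infinite and let $C$ be a nonempty set of admissible cardinals with $|C|\le\mathfrak n$. Assume one of the following:

- $\mathfrak n=\aleph_0$ and $0\notin C$;
- $\mathfrak n>\aleph_0$ and $|\{i:d_i\ge\kappa\}|\ge\mathfrak n$ for every $\kappa\in C$.

Then $U(\mathfrak n,\sup C)$ embeds in $X$.

*Proof.* *Disjoint channels.* We first choose, for each $k\in\mathfrak n\times C$, a channel of the same type as $k$, so that all gains exceed $1/2$ and the supports are pairwise disjoint.

If $\mathfrak n>\aleph_0$, use a recursion of length $\mathfrak n$. At each step, the output indices already used lie in an invariant set of size less than $\mathfrak n$. Proposition 4.9 supplies the next channel.

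If $\mathfrak n=\aleph_0$, enumerate the index set by the positive integers. By Lemma 4.10, choose channels of gain greater than $5/8$ whose supports $A_k$ and output marginals $\nu_k$ satisfy $\nu_l(A_k)<2^{-k-3}$ for $l<k$. Then remove $\bigcup_{k>l}A_k$ from the support of the $l$th channel. By Remark 4.8, its gain remains greater than $1/2$.

Denote the data of the resulting channels by $i_k,\Lambda_k,q_k,\sigma_k$, and their supports by $A_k$. Apply Lemma 2.3 to the finitely additive measures
$$K\longmapsto m_{q_k}\bigl(1_{\bigcup_{l\in K}A_l}\bigr),$$
whose masses are at most $\|W\|$. We obtain a full set $K$ such that, for all $k\in K$,
$$\langle q_k,W1_{B_k}\rangle\le\tfrac18,\qquad\text{where }B_k=\bigcup_{l\in K\setminus\{k\}}A_l.\tag{3}$$

*The embedding.* Choose distinct elements $k(t,\kappa,m)\in K$ of type at least $\kappa$, for $t<\mathfrak n$, $\kappa\in C$, and $m\ge1$.

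For $k=k(t,\kappa,m)$, apply Proposition 3.7 to the coupling and type of the $k$th channel, with this $m$ and with $\delta=1/(8\|q_k\|_\infty)$. Take $S$ to contain coordinates determining $q_k$, $\sigma_k$, $\theta$, $Z$, and the restriction of $W1_{B_k}$ to $\{i_k\}\times G$. Let $b_k$ be the resulting map.

For $f=(f_t)\in U(\mathfrak n,\sup C)$, let $f_t^\kappa$ be the conditional expectation of $f_t$ onto the first $\kappa$ coordinates. We also regard it as a function on $D_{\kappa'}$ for $\kappa'\ge\kappa$. Define
$$Jf=\sum_{t,\kappa,m}\sigma_{k(t,\kappa,m)}\cdot\bigl(f_t^\kappa\circ b_{k(t,\kappa,m)}\bigr).$$
The supports are disjoint, so $J$ is a linear contraction into $L^\infty(\Omega)$.

*The lower bound.* Let $\|f\|=1$ and $0<\varepsilon<1$. After multiplying $f$ by a scalar of modulus one, we can choose $t,H,s$ such that $a=(f_t)_{H,s}$ is real and greater than $1-\varepsilon$. Choose $\kappa\in C$ with $H\subset\kappa$, and choose $m\ge\max(1,|H|)$.

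Put $k=k(t,\kappa,m)$, and let $p=p_{H,s}$ be the function associated with $b_k$. Independence gives $\|q_kp\|_1=1$. Write $Jf=h+h'$, where $h$ is the $k$th summand.

Since $|h'|\le1_{B_k}$, independence and (3) give
$$|\langle q_kp,Ph'\rangle|\le\langle q_kp,W1_{B_k}\rangle=\langle q_k,W1_{B_k}\rangle\le\tfrac18.$$
Lemmas 4.3 and 4.4, followed by (b) on $Z$ and (a) on $Z^c$, give
$$\begin{aligned}
\operatorname{Re}\langle q_kp,Ph\rangle
&=\operatorname{Re}\int q_kp\,\sigma_k\theta\,(f_t^\kappa\circ b_k)\,d\rho\\
&\ge a\operatorname{Re}\int_Zq_k\sigma_k\theta\,d\rho-\tfrac18-\int_{Z^c}q_k|\sigma_k|\,d\rho\\
&\ge\tfrac12-\varepsilon\|T\|-\tfrac18.
\end{aligned}$$
The last step uses $\int q_k\,d\rho\le\|T\|$.

Letting $\varepsilon\to0$, we obtain $\|PJf\|\ge1/4$. Since $P=ER$, it follows that
$$\|RJf\|\ge\frac{\|f\|}{4\|E\|}$$
for every $f$. Thus $RJ$ is the required embedding. ∎

## 5. Identification of injective dual spaces

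We use the following form of Pełczyński's decomposition method.

**Lemma 5.1.** Let $X,V_1,\dots,V_r$ be injective spaces with $V_k\cong\ell^\infty(V_k)$ for each $k$. If every $V_k$ embeds in $X$ and $X$ embeds in $V=V_1\oplus\dots\oplus V_r$, then $X\cong V$.

*Proof.* Each $V_k$ is isomorphic to its square and to a complemented subspace of $X$. Hence $X\cong X\oplus V_k$ for each $k$, and so $X\cong X\oplus V$.

Also, $V\cong X\oplus X'$ for some $X'$. Therefore
$$V\cong\ell^\infty(V)\cong\ell^\infty(X)\oplus\ell^\infty(X')\cong X\oplus V.\qquad∎$$

**Theorem 5.2.** Every infinite-dimensional injective Banach space $X$ that is isomorphic to a dual space is isomorphic to a finite direct sum of spaces $U(\mathfrak n,\kappa)$ with $\mathfrak n$ infinite.

*Proof.* By Proposition 4.2, $X$ embeds in $\bigoplus_{i\in I}L^\infty(D_{d_i})$. We divide the summands into finitely many groups. The sum of each group will embed in a space $U(\mathfrak n,\kappa)$ that itself embeds in $X$.

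*Indices with $d_i\le\tau$.* For these indices, $L^1(D_{d_i})$ has density at most $\tau$, so its dual embeds isometrically in $\ell^\infty(\tau)$. Hence the sum of these summands embeds in $U(\tau,0)$.

If $\tau=\aleph_0$, this space embeds in $X$ by §1.4. If $\tau>\aleph_0$, it embeds in $X$ by Proposition 4.12 with $\mathfrak n=\tau$ and $C=\{0\}$.

*Indices with $d_i>\tau$.* For cardinals $\kappa>\tau$, put
$$N(\kappa)=\aleph_0+|\{i:d_i\ge\kappa\}|.$$
This cardinal-valued function is nonincreasing, so it takes finitely many values.

If $d_i$ is admissible, put $C(i)=\{d_i\}$. Otherwise $d_i$ is singular, and Definition 4.6 gives
$$\operatorname{cf}d_i\le N(\kappa)\qquad(\tau<\kappa<d_i).$$
In this case, let $C(i)$ be a cofinal set of $\operatorname{cf}d_i$ regular cardinals in $(\tau,d_i)$ on which $N$ is constant.

In both cases, $C(i)$ consists of admissible cardinals and has supremum $d_i$. The function $N$ has a constant value $\mathfrak n_i$ on it, and $|C(i)|\le\mathfrak n_i$.

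For each of the finitely many values $\mathfrak n$ of $\mathfrak n_i$, put
$$I_{\mathfrak n}=\{i:d_i>\tau,\ \mathfrak n_i=\mathfrak n\},\qquad C_{\mathfrak n}=\bigcup_{i\in I_{\mathfrak n}}C(i).$$
Every $i\in I_{\mathfrak n}$ satisfies $d_i\ge\min C_{\mathfrak n}$. Hence $|I_{\mathfrak n}|\le N(\min C_{\mathfrak n})=\mathfrak n$, and so $|C_{\mathfrak n}|\le\mathfrak n$.

Since $d_i\le\sup C_{\mathfrak n}$ for $i\in I_{\mathfrak n}$, the sum $\bigoplus_{i\in I_{\mathfrak n}}L^\infty(D_{d_i})$ embeds in $U(\mathfrak n,\sup C_{\mathfrak n})$. Since $N=\mathfrak n$ on $C_{\mathfrak n}$, Proposition 4.12 embeds the latter space in $X$.

Every $U(\mathfrak n,\kappa)$ with $\mathfrak n$ infinite is injective and isometric to its countable $\ell^\infty$-sum. Lemma 5.1 now yields
$$X\cong U(\tau,0)\oplus\bigoplus_{\mathfrak n}U(\mathfrak n,\sup C_{\mathfrak n}).\qquad∎$$

**Remark 5.3.** The predual is what guarantees that the normal part $T$ of $P^*$ is large, through the identity $T|_Y=\mathrm{id}$. For an arbitrary projection on $L^\infty(\Omega)$, the normal part can vanish. The argument therefore does not decide whether injective spaces without an isomorphic predual are isomorphic to 1-injective spaces.
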